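\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\co{\colon\thinspace}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Sieg}{\mathfrak{H}}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sign}{Sign}

\begin{document}

\title[Genus two Lefschetz fibrations]{The geography of genus two Lefschetz fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every closed oriented surface, we determine all pairs $(n,s)$ for which there is a genus two Lefschetz fibration over it with $n$ non-separating and $s$ separating vanishing cycles. We also determine the pairs that occur with simply connected total space. The extremal fibrations are obtained by gluing four blocks along a single mapping class, two of which are constructed from maps into the Siegel upper half space. As applications, we list the stable isomorphism classes in genus two, find indecomposable genus two fibrations with arbitrarily many singular fibers, and compute the minimal number of singular fibers over every base.
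\end{abstract}

\maketitle

\section{Introduction}

The classification of Lefschetz fibrations splits into two questions: which numerical invariants occur, and how far they determine a fibration. In genus two the invariants are the genus $h$ of the base and the numbers $n$ and $s$ of non-separating and separating vanishing cycles. Much is known about the second question. Siebert and Tian \cite{ST} proved that fibrations over the sphere with $s=0$ and transitive monodromy are holomorphic. Auroux \cite{Au} over the sphere, and Endo and Kamada \cite{EK} over any base, showed that $(n,s)$ determines a fibration up to fiber sums with copies of a standard one. These theorems do not say which pairs $(n,s)$ occur.

This is the geography problem. The number $n+2s$ is divisible by $10$, and the signature bounds $s$ in terms of $n$ and $h$ (see Ozbagci \cite{Oz}, Monden \cite{Mo}, and Baykur and Korkmaz \cite{BK}). Over the sphere the bound is $s\leq 2n-5$, and Nakamura \cite{Na} realized a large part of the resulting region. Xiao \cite{Xi} found holomorphic fibrations with $(n,s)=(4,3)$, $(6,7)$ and $(12,19)$, whose monodromies have recently been studied by Huang \cite{Hu} and Szab\'o \cite{Sz}. All the examples over the sphere that we have found in the literature satisfy $s\leq 19n/12$. No fiber sum of finitely many given examples can fill the remaining sector, because $2n-s$ is positive and additive.

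In this paper we solve the geography problem in genus two over every base (Theorem \ref{main}). Suppose that $n+2s$ is a positive multiple of $10$. For $h\geq 1$ the pair $(n,s)$ occurs if and only if
\[
s\leq 2n+10(h-1).
\]
Over the sphere the same criterion holds with five exceptions: $(10,0)$ and $(8,1)$ do not occur, while Xiao's three pairs do. It follows that the simply connected total spaces fill exactly the region
\[
\chi_h\geq 1,\qquad 2\chi_h-6\leq c_1^2\leq 6\chi_h-4
\]
(Corollary \ref{chern}). It also follows that there are genus two fibrations over the sphere with arbitrarily many singular fibers which are not fiber sums (Corollary \ref{indec}). Finally, the minimal number of singular fibers is $7$, $6$ and $5$ for $h=0$, $h=1$ and $h\geq 2$, respectively (Corollary \ref{minimal}). The value for $h=1$ disagrees with the one stated by Stipsicz and Yun \cite{SY} (see Remark \ref{conflict}).

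The main task is to construct fibrations with $s=2n+10(h-1)$. Instead of taking fiber sums, we glue fibrations along a circle with non-trivial monodromy. Following Mess \cite{Me}, we view a genus two fibration as an equivariant map into the Siegel upper half space, in which the separating vanishing cycles correspond to intersections with the locus of products of elliptic curves. The key observation is that all axes of all integral symplectic matrices with minimal polynomial $t^2-3t+1$ carry the same monodromy, provided that they miss this locus (Proposition \ref{axis}). Pieces coming from unrelated arithmetic groups can therefore be glued to each other.

\section{Lefschetz fibrations and their types}

In this section we fix notation and derive the necessary conditions. See Matsumoto \cite{Ma}, Gompf and Stipsicz \cite{GS}, and Farb and Margalit \cite{FM} for background.

\subsection{Fibrations and monodromies}

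Let $\Sigma$ be a closed oriented surface of genus two and $\mathcal{M}_2$ its mapping class group. We write $t_a$ for the right-handed Dehn twist along a curve $a$. Let $c_1,\ldots,c_5$ be a standard chain of curves on $\Sigma$, and put
\[
\zeta_i=t_{c_i},\qquad \Delta_1=(\zeta_1\zeta_2)^3,\qquad \Delta_2=(\zeta_4\zeta_5)^3.
\]
Then $\sigma=\Delta_1^2=\Delta_2^2$ is the twist along the curve $c$ separating $c_1\cup c_2$ from $c_4\cup c_5$. The element $\iota=\Delta_1\Delta_2^{-1}$ is the hyperelliptic involution, which is central in $\mathcal{M}_2$.

\begin{defn}
Let $B$ be a compact connected oriented surface. A {\it Lefschetz fibration} over $B$ is a smooth map $f\co X\to B$ from a compact oriented $4$--manifold which is a $\Sigma$--bundle outside finitely many interior fibers. Each of these fibers has one critical point, near which $f(z_1,z_2)=z_1z_2$ in oriented complex coordinates, and its vanishing cycle is essential. We say that $f$ has {\it type} $(n,s)$ if it has $n$ non-separating and $s$ separating vanishing cycles.
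\end{defn}

Thus all our fibrations have genus two, are relatively minimal, and are chiral in the terminology of \cite{EK}. It is convenient to put
\[
\lambda=\frac{n+2s}{10},\qquad m=\frac n2,
\]
and to denote the type $(n,s)=(2m,5\lambda-m)$ also by $[\lambda,m]$.

We use three standard operations. A $\Sigma$--bundle over a circle whose monodromy is a product of right-handed twists extends to a Lefschetz fibration over a disk, with one singular fiber for each factor. Two boundary circles whose monodromies are inverse up to conjugation can be glued. Since $\iota$ is central, the monodromies of two boundary circles can be multiplied by $\iota$ without changing the type, by cutting and regluing over an arc which joins them.

We also use the lantern relation in the following form (cf.\ Endo and Gurtas \cite{EG}). Let $a,b,x$ be disjoint, pairwise non-isotopic, non-separating curves, oriented so that $[x]=[a]+[b]$. Then
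\begin{equation}\label{lantern}
t_a^2t_b^2=t_xt_yt_z=t_yt_zt_x,
\end{equation}
where $y$ and $z$ are disjoint from $a\cup b$, the curve $z$ is separating, and $[y]=[a]-[b]$.

\subsection{Necessary conditions}

Put $\Lambda=H_1(\Sigma;\Z)$ and $V=\Lambda\otimes\R$, and let $\omega$ be the intersection form.

\begin{thm}[Matsumoto \cite{Ma}]\label{matsumoto}
If $B$ is closed, then $\lambda$ and $m$ are integers and $\Sign(X)=-(3n+s)/5$.
\end{thm}

\begin{thm}[Meyer \cite{Mey}]\label{meyer}
Consider a surface bundle over a compact oriented surface $B_0$, and let $V$ be the local system of first real homology groups of the fibers. Up to a universal sign, the signature of the total space is that of the cup product form on the image of $H^1(B_0,\partial B_0;V)\to H^1(B_0;V)$. For a pair of pants with monodromies $A_1$, $A_2$, $(A_1A_2)^{-1}$ on $V$, it is up to sign the signature of the form $\omega(x+y,(1-A_2)y')$ on
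\[
\{(x,y)\in V\oplus V\mid (A_1^{-1}-1)x+(A_2-1)y=0\}.
\]
\end{thm}

Let $B_0$ be the complement in $B$ of small disks around the critical values, and let $\tau(f)$ be the signature of $f^{-1}(B_0)$. A neighborhood of a singular fiber has signature $0$ if the vanishing cycle is non-separating, and $-1$ otherwise. For closed $B$ we therefore have
\begin{equation}\label{tau}
\tau(f)=\Sign(X)+s=4\lambda-2m.
\end{equation}

The inequalities in the next proposition are of a familiar kind (cf.\ \cite{Oz,Mo,BK,Na}). We include a proof, since we need the exact list of exceptions.

\begin{prop}\label{necessary}
Let $f\co X\to B$ be a Lefschetz fibration of type $[\lambda,m]\neq[0,0]$ over a closed surface of genus $h$.

{\rm (1)} If $h\geq 1$, then $\lambda\leq m+2h-2$.

{\rm (2)} If $h=0$, then either $2\leq\lambda\leq m-2$, or $b_1(X)=2$ and $[\lambda,m]$ is one of $[1,2]$, $[1,3]$, $[2,3]$, $[5,6]$.
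\end{prop}

\begin{proof}
Let $d$ be the dimension of the subspace of $V$ fixed by the monodromy. The image in Theorem \ref{meyer} is $H^1(B;j_*V)$, where $j$ is the inclusion of the set of regular values. The sheaf $j_*V$ has Euler characteristic $4(2-2h)-n$, and its cohomology groups in degrees $0$ and $2$ have dimension $d$. Hence $|\tau(f)|\leq 8(h-1)+2m+2d$, and \eqref{tau} gives
\begin{equation}\label{bounds}
2-2h-\frac d2\leq\lambda\leq m+2h-2+\frac d2.
\end{equation}

If $h\geq1$, we apply \eqref{bounds} to the pull-back of $f$ by a connected covering of degree $k$. We obtain $k\lambda\leq k(m+2h-2)+2$ for every $k$, which proves (1).

Suppose that $h=0$. Let $U\subset V$ be the span of the vanishing cycles, so that $d=4-\dim U=b_1(X)$. If $m=0$, then \eqref{bounds} gives $\lambda=0$, so we have $m>0$. A non-empty product of right-handed transvections along non-zero vectors of an isotropic subspace is not the identity. Hence $U$ is not isotropic and $d\leq2$. If $d\leq 1$, then \eqref{bounds} gives $2\leq\lambda\leq m-2$.

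Assume that $d=2$. Then $V=U\oplus U^{\perp}$, and $1\leq\lambda\leq m-1$. The form $\omega$ on $\Lambda\cap U$ is $e$ times a unimodular form for some integer $e>0$. Thus the monodromy on $\Lambda\cap U$ is that of an elliptic fibration over the sphere with $n$ singular fibers of type $I_e$. That fibration has signature $-2en/3$, and a neighborhood of each singular fiber has signature $1-e$. The trivial local system $U^\perp$ contributes nothing to the signature, so $\tau(f)=en/3-n$. By \eqref{tau} we obtain $em=6\lambda$. If $\lambda=1$ or $\lambda=m-1$, it follows that $m$ divides $6$. Since $2\leq m\leq 5\lambda$, only the four listed types remain.
\end{proof}

\section{Period descriptions}

In this section we describe Lefschetz fibrations by maps into the Siegel upper half space, and compute the monodromy along certain geodesics.

\subsection{Mirrors}

Let $\Sieg$ be the Siegel upper half space, regarded as the set of complex structures $J$ on $V$ for which $\omega(x,Jy)$ is an inner product. The group $\Sp(\Lambda)$ acts on it by conjugation.

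\begin{defn}
A {\it splitting} is an involution $r\in\Sp(\Lambda)$ of the form $1\oplus(-1)$ for an orthogonal decomposition of $\Lambda$ into two lattices of rank two. Its {\it mirror} is $H_r=\{J\in\Sieg\mid Jr=rJ\}$.
\end{defn}

A splitting is self-adjoint for $\omega$, has trace zero, and is congruent to the identity modulo $2$. The following form of the Torelli theorem in genus two is classical.

\begin{thm}[cf.\ Mess \cite{Me}]\label{torelli}
The mirrors form a locally finite family of disjoint, totally geodesic, complex hypersurfaces. There is an $\Sp(\Lambda)$--equivariant holomorphic family of stable curves of genus two over $\Sieg$ whose period map is the identity. Its fibers are smooth outside the mirrors. Over a mirror they consist of two elliptic curves joined at a node, and the monodromy around the mirror is the right-handed twist along the corresponding separating curve.
\end{thm}

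For $a\in\Lambda$, let $T_a$ be the transvection $x\mapsto x+\omega(a,x)a$.

\begin{lem}\label{recipe}
Let $Y$ be the complement of $n$ interior points in a compact oriented surface $B$. Let $\rho\co\pi_1(Y)\to\Sp(\Lambda)$ be a homomorphism, and $F\co\tilde Y\to\Sieg$ a continuous $\rho$--equivariant map from the universal cover. Suppose that the following conditions hold:

{\rm (i)} the preimage of the mirrors projects to a finite subset of the interior of $Y$, and all local intersection numbers of $F$ with mirrors are positive;

{\rm (ii)} each puncture has a neighborhood, identified with a punctured disk, over which $F$ is holomorphic, and $\rho$ sends a loop around the puncture to $T_a^{\pm1}$ for some primitive $a\in\Lambda$.

Then there is a Lefschetz fibration over $B$ with exactly $n$ non-separating vanishing cycles whose restriction to $\partial B$ is the bundle induced by $F$.
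\end{lem}

\begin{proof}
The map $F$ induces a $\Sigma$--bundle over the complement in $Y$ of the finite set in (i). Its monodromy around each point of that set is a positive power of a separating twist.

Near a puncture the bundle is a holomorphic family of curves with unipotent monodromy on homology. It has stable reduction without base change \cite[Theorem 2.4]{DM}. Hence its monodromy is a product of right-handed twists along disjoint curves $a_i$. Comparing the actions on $\Lambda$, we get $\sum[a_i]\otimes[a_i]=\pm a\otimes a$. Since $a$ is primitive, exactly one factor is non-separating. We now fill in a disk at each of these points and at each puncture.
\end{proof}

\subsection{Golden matrices}

Put $\phi=(1+\sqrt5)/2$ and $\OO=\Z[\phi]$. We denote Galois conjugation by a bar, and the trace and norm by $\Tr$ and $N$. Note that $\Tr(\phi)=1$ and $N(\phi)=-1$.

\begin{defn}
An element $\gamma\in\Sp(\Lambda)$ is {\it golden} if $\gamma^2-3\gamma+1=0$.
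\end{defn}

For example, the mapping class
\[
\ell=\zeta_1\zeta_2^{-1}\zeta_5\zeta_4^{-1}
\]
acts on $\Lambda$ by a golden matrix.

Given a golden $\gamma$, we make $\Lambda$ a free $\OO$--module of rank two by letting $\phi$ act as $\gamma-1$. Then $\gamma$ is multiplication by $\phi^2$, and $\theta=\gamma-\gamma^{-1}$ is multiplication by $\sqrt5$. We have $\omega(\alpha x,y)=\omega(x,\bar\alpha y)$ for $\alpha\in\OO$. Since $\sqrt5$ generates the different of $\OO$, there is a unique unimodular Hermitian form $\langle\ ,\ \rangle$ on $\Lambda$, linear in the first variable, with
\[
\omega(x,y)=\Tr\big(\langle x,y\rangle/\sqrt5\big).
\]

\begin{lem}\label{conj}
The Hermitian form has an orthonormal basis. In particular, all golden elements are conjugate in $\Sp(\Lambda)$.
\end{lem}

\begin{proof}
Choose $x\in\Lambda$ for which $k=|\langle x,x\rangle|$ is positive and minimal. Then $x$ is primitive over $\OO$ and extends to a basis $x,y$. Put $\beta=\langle y,x\rangle$. Adding a multiple of $x$ to $y$, we may assume that $\beta/k=u+v\phi$ with $|u|,|v|\leq1/2$. Then $|N(\beta)|=k^2|u^2+uv-v^2|\leq k^2/2$.

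Suppose that $k\geq2$. The equality $\langle x,x\rangle\langle y,y\rangle-N(\beta)=\pm1$ gives $|\langle y,y\rangle|<k$. Hence $\langle y,y\rangle=0$ and $\beta$ is a unit. But then
\[
\langle x+\alpha y,x+\alpha y\rangle=\langle x,x\rangle+\Tr(\alpha\beta)
\]
takes every integer value, which contradicts minimality.

Thus $k=1$, and $\Lambda$ has an orthogonal basis of vectors of square $\pm1$. Multiplication by $\phi$ changes the sign of a square.
\end{proof}

The eigenspaces $V_+$ and $V_-$ of $\gamma$ are Lagrangian. Put
\[
\mathcal{P}=\{J\in\Sieg\mid J\theta=-\theta J\}.
\]
The elements of $\mathcal{P}$ exchange $V_+$ and $V_-$. Restricting $\omega(x,Jy)$ to $V_+$ identifies $\mathcal{P}$ with the cone of inner products on $V_+$, on which $\gamma$ acts by scaling.

\begin{defn}
An {\it axis} of $\gamma$ is a ray in the cone $\mathcal{P}$. It is {\it free} if it meets no mirror.
\end{defn}

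The axes form a hyperbolic plane $\mathbb{D}$, and the free axes form an open subset of it. For a free axis $\mathcal{A}$, Theorem \ref{torelli} gives a $\Sigma$--bundle over the circle $\mathcal{A}/\langle\gamma\rangle$. We call its monodromy the {\it monodromy of} $\mathcal{A}$. It is a conjugacy class in $\mathcal{M}_2$ which depends on $\mathcal{A}$ in a locally constant way.

\begin{lem}\label{wall}
Let $r$ be a splitting and $J\in\mathcal{P}\cap H_r$. Write $r=p+q$, where $p$ commutes and $q$ anticommutes with $\theta$.

{\rm (1)} Either $q=0$ or $p^2=1/5$.

{\rm (2)} Some element of $\Sp(\Lambda)$ commuting with $\gamma$ acts on $\mathbb{D}$ as the reflection in a geodesic passing through the axis of $J$.
\end{lem}

\begin{proof}
The involutions $r=p+q$ and $\theta^{-1}r\theta=p-q$ are self-adjoint for $\omega$, have trace zero, and commute with $J$. Hence $p$ and $q$ are traceless Hermitian operators on the complex plane $(V,J)$. Their squares are non-negative scalars, and $p^2+q^2=1$. Since $\theta=2\phi-1$, we have
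\[
\theta p=\phi r+r\phi-r,\qquad \theta q=\phi r-r\phi.
\]
Both are endomorphisms of $\Lambda$, and the second is divisible by $2$ because $r\equiv1$ modulo $2$. So $(\theta q)^2=-5q^2$ is an integer divisible by $4$. As $0\leq q^2\leq1$, we obtain $q^2=0$ or $q^2=4/5$. This proves (1).

If $q=0$, put $g=r$. Otherwise put $g=\phi\theta p$. In the latter case $\theta p$ is an integral skew-adjoint involution, so it multiplies $\omega$ by $-1$, as does $\phi$. In both cases $g$ belongs to $\Sp(\Lambda)$, commutes with $\gamma$, and restricts on $V_+$ to a non-zero multiple of $p$.

The restrictions of $p$ to $V_+$ and $V_-$ are conjugate by $J$, so both have trace zero. Hence $p|_{V_+}$ is a multiple of an orthogonal reflection for the inner product defined by $J$. This proves (2).
\end{proof}

\begin{prop}\label{axis}
For every golden $\gamma$, the free axes are dense in $\mathbb{D}$, and the monodromy of each of them is the conjugacy class of $\ell$.
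\end{prop}

\begin{proof}
The centralizer $Z$ of $\gamma$ in $\Sp(\Lambda)$ is a discrete subgroup of ${\rm GL}(V_+)$ containing a cocompact group of scalars. Its image in the isometry group of $\mathbb{D}$ is therefore discrete. The geodesics fixed by its reflections cut $\mathbb{D}$ into chambers, which $Z$ permutes transitively.

By Lemma \ref{wall} every open chamber consists of free axes, so the monodromy is constant on it. The monodromy is also invariant under $Z$. Hence it is the same for all free axes. By Lemma \ref{conj} it does not depend on $\gamma$ either. Call this conjugacy class $\mathcal{L}$. Since $\gamma^{-1}$ is golden and has the same axes as $\gamma$, the class $\mathcal{L}$ is closed under inversion.

Now let $\gamma$ be the action of $\ell$ on $\Lambda$, and $r$ the splitting defined by $c$. The mirror $H_r$ contains an axis of $\gamma$. The monodromy of a nearby free axis preserves a separating curve and both of its sides, and acts on the homology of each side with trace $3$. All elements of trace $3$ in $\SL(2,\Z)$ are conjugate. Hence $\mathcal{L}$ contains $\ell\sigma^j$ for some integer $j$.

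An element conjugating $\ell\sigma^j$ to its inverse preserves their canonical reduction curve $c$. The group of mapping classes preserving both sides of $c$ is the quotient of the product of the braid groups $\langle\zeta_1,\zeta_2\rangle$ and $\langle\zeta_4,\zeta_5\rangle$ by the relation $\Delta_1^2=\Delta_2^2$. The exponent sum is a homomorphism on this group, invariant under conjugation by the stabilizer of $c$. Its value on $\ell\sigma^j$ is $12j$. Thus $12j=-12j$ and $j=0$.
\end{proof}

The element $-1\in\Sp(\Lambda)$ acts on every smooth fiber in Theorem \ref{torelli} by the hyperelliptic involution. So if we divide a free axis by $-\gamma$ instead of $\gamma$, the monodromy becomes
\[
\kappa=\iota\ell.
\]
Both $\ell$ and $\kappa$ are conjugate to their inverses.

\section{Four blocks}

In this section we construct the fibrations from which the examples will be assembled.

\begin{defn}
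A {\it block} is a Lefschetz fibration over a surface with non-empty boundary such that the monodromy along every boundary circle is conjugate to $\kappa$.
\end{defn}

Blocks can be glued along any pairs of boundary circles.

\subsection{The one-holed torus and the disk}

\begin{lem}\label{torus}
There is a block of type $(0,0)$ over a one-holed torus.
\end{lem}

\begin{proof}
We have $\kappa=(\Delta_1\zeta_1\zeta_2^{-1})(\Delta_2\zeta_4\zeta_5^{-1})^{-1}$. The two expressions in parentheses are conjugate, so $\kappa$ is a commutator.
\end{proof}

For a Lefschetz fibration over a disk or a sphere, let $G$ denote the quotient of $\pi_1(\Sigma)$ by the normal closure of the vanishing cycles. We call the fibration {\it full} if $G$ is trivial. The total space of a full fibration is simply connected.

\begin{prop}\label{disk}
There are blocks over a disk of types $(10,0)=[1,5]$, $(8,1)=[1,4]$ and $(4,3)=[1,2]$. The first two are full, and the third has $G\cong\Z/5$.
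\end{prop}

\begin{proof}
From $\Delta_1=\zeta_1^2\zeta_2\zeta_1^2\zeta_2$ and $\Delta_2=\zeta_5^2\zeta_4\zeta_5^2\zeta_4$ we obtain
\[
\kappa=\Delta_1\Delta_2\,\ell\,\sigma^{-1}=\zeta_1^3\zeta_2\zeta_1^2\cdot\zeta_5^3\zeta_4\zeta_5^2\cdot\sigma^{-1}.
\]
Put $a=c_1$ and $b=c_5$. Then $\kappa$ is conjugate to
\[
K=\zeta_2\zeta_4\,t_a^5t_b^5\,\sigma^{-1}.
\]

There is a lantern relation $t_a^2t_b^2=t_xt_y\sigma$ with $y=c_3$. We orient the curves so that $[x]=[a]+[b]$ and $[y]=[a]-[b]$. Since $t_x$ commutes with $t_a$ and $t_b$, we also have
\[
t_a^4t_b^4=t_x(t_xt_y\sigma)t_y\sigma=t_x^2t_y^2\sigma'\sigma,\qquad\text{where }\sigma'=t_y^{-1}\sigma t_y.
\]
Hence
\[
K=\zeta_2\zeta_4\,t_a^3t_b^3\,t_xt_y=\zeta_2\zeta_4\,t_at_b\,t_x^2t_y^2\,\sigma'.
\]
These factorizations have types $(10,0)$ and $(8,1)$. They are full because they contain $\zeta_1,\zeta_2,\zeta_4,\zeta_5$.

Applying \eqref{lantern} to the triples $(b,x,a)$ and $(a,y,b)$, we get
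\[
t_b^2t_x^2=t_u\sigma_1t_a,\qquad t_a^2t_y^2=t_v\sigma_2t_b,
\]
where $\sigma_1$ and $\sigma_2$ are separating twists, $[u]=[a]+2[b]$, and $[v]=2[a]-[b]$. Therefore
\[
t_at_bt_x^2t_y^2=t_b^{-1}(t_b^2t_x^2)t_at_y^2=t_b^{-1}t_u\sigma_1(t_a^2t_y^2)=t_b^{-1}(t_u\sigma_1t_v\sigma_2)t_b.
\]
This gives a factorization of $K$ of type $(4,3)$. Its vanishing cycles span the sublattice
\begin{equation}\label{span}
\big\langle\,[c_2],\ [c_4],\ [a]+2[b],\ 2[a]-[b]\,\big\rangle
\end{equation}
of index $5$ in $\Lambda$.

It remains to see that $G$ is abelian. Regard $\pi_1(\Sigma)$ as the subgroup of words of even length in the orbifold group
\[
\langle x_1,\ldots,x_6\mid x_i^2=x_1\cdots x_6=1\rangle
\]
of $\Sigma/\iota$, so that $c_i=x_ix_{i+1}$ and $c=(x_1x_2x_3)^2$. Every simple closed curve is invariant under $\iota$, so it has the same normal closure in both groups. The curve of $\sigma'$ is $(x_1x_2x_4')^2$, where $x_4'$ is $x_4$ or $x_3x_4x_3$. Killing $c_2$ and $c_4$ gives $x_2=x_3$, $x_4=x_5$ and $x_6=x_1$. If we also kill the curve of $\sigma'$, we obtain a group generated by three involutions $x_1,x_2,x_4'$ whose product is an involution. Its subgroup of even words is a quotient of $\Z^2$.
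\end{proof}

\subsection{The annulus}

In the next two constructions we use Lemma \ref{conj} to identify $\Lambda$ with $\OO^2$, with the form $\langle x,y\rangle=x_1\bar y_1+x_2\bar y_2$ and with $\gamma=\phi^2$.

The annulus lies in the family of Jacobians with an elliptic subcover of degree six, which was studied by Xiao \cite{Xi}. Its period map is not holomorphic. Positivity of the intersections comes instead from a Lipschitz bound.

\begin{prop}\label{annulus}
There is a block of type $(2,4)=[1,1]$ over an annulus.
\end{prop}

\begin{proof}
{\it Step 1: the representation.} The vector $a=(\phi+2,1)$ has $\langle a,a\rangle=6$. On the primitive sublattice $\Lambda_1=\OO a$, the form $\omega$ is six times a unimodular form. Put $V_1=\Lambda_1\otimes\R$ and $V_2=V_1^\perp$. In the basis $\phi a,a$ of $\Lambda_1$, consider
\[
A=\gamma|_{V_1}=\begin{pmatrix}2&1\\1&1\end{pmatrix},\qquad
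C=\begin{pmatrix}1&1\\1&2\end{pmatrix}.
\]
They satisfy
\begin{equation}\label{commutator}
-ACA^{-1}C^{-1}=1+6\begin{pmatrix}1&-1\\1&-1\end{pmatrix}.
\end{equation}

Let $\HH_i$ be the hyperbolic plane of complex structures on $V_i$ compatible with $\omega$. The product $\HH_1\times\HH_2$ is a complex submanifold of $\Sieg$. The matrices $A$ and $C$ freely generate the commutator subgroup of $\SL(2,\Z)$, and the quotient of $\HH_1$ by this group is a once-punctured torus. Let $L$ be the length of the simple closed geodesic of $A$. Cutting along it gives a once-punctured annulus $Y_0$. Let $Y$ be the union of two consecutive copies of $Y_0$ in the corresponding infinite cyclic cover. Its universal cover $\tilde Y$ is a convex subset of $\HH_1$.

The group $\pi_1(Y)$ is freely generated by $A$ and two loops $P_1,P_2$ around the punctures, chosen so that $A'=AP_1P_2$ is the second boundary loop. The matrix $A'$ is conjugate to $A$. Each $P_i$ is conjugate to $(ACA^{-1}C^{-1})^{\pm1}$. By \eqref{commutator}, the matrix $-P_i$ is the restriction to $V_1$ of $T_{a_i}^{\varepsilon_i}$ for some primitive $a_i\in\Lambda_1$ and some sign $\varepsilon_i$. Define
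\[
\rho(A)=\gamma,\qquad \rho(P_i)=T_{a_i}^{\varepsilon_i}.
\]
Then $\rho$ induces the given action of $\pi_1(Y)$ on $\HH_1$. On $V_2$ we have $\rho(g)=\gamma^{w(g)}$, where $w\co\pi_1(Y)\to\Z$ sends $A$ to $1$ and each $P_i$ to $0$. On $V_1$ we have $\rho(A')=A(-P_1)(-P_2)=A'$. Thus $\rho(A')$ has trace $3$ on both $V_1$ and $V_2$, so it is golden.

{\it Step 2: the period map.} The surface $Y_0$ is made of two hyperbolic pentagons, each with four right angles and one ideal vertex. They are glued along a segment $e$ and two rays. The other two sides of each pentagon have length $L/2$, and each is the common perpendicular of $e$ and one of the rays. Hence both rays lie at distance at least $L/2$ from $e$.

Take the function $\min\{{\rm dist}(\,\cdot\,,e),L/2\}$ on one pentagon and its negative on the other. This defines a $1$--Lipschitz map $Y_0\to\R/L\Z$ which is isometric on both boundary circles and constant near the puncture. We use it on both copies of $Y_0$, adding a constant on the second so that the maps agree on the common circle. After a change of sign if necessary, the result lifts to a $1$--Lipschitz function $\xi\co\tilde Y\to\R$ with $\xi(gz)=\xi(z)+w(g)L$.

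Let $\alpha\co\R\to\HH_2$ be the unit speed geodesic with $\gamma\alpha(t)=\alpha(t+L)$. For $\delta\in\R$, put
\[
F(z)=z\oplus\alpha(\xi(z)+\delta).
\]
This map is $\rho$--equivariant and holomorphic near the punctures. It sends each boundary line of $\tilde Y$ onto an axis of the corresponding golden element.

{\it Step 3: the intersections.} Let $r$ be a splitting whose mirror meets $\HH_1\times\HH_2$. Since $r$ is self-adjoint, its diagonal blocks with respect to $V_1\oplus V_2$ are rational scalars. Its block $R\co V_2\to V_1$ is non-zero, because $\Lambda_1$ is not unimodular. The point $J_1\oplus J_2$ lies in $H_r$ if and only if $J_1R=RJ_2$. So $R$ is invertible, and $H_r\cap(\HH_1\times\HH_2)$ is the graph of an orientation preserving isometry $R\co\HH_2\to\HH_1$. It follows that $F(z)\in H_r$ if and only if $z=R\alpha(t)$ for some $t$ with
\[
u_r(t):=t-\xi(R\alpha(t))=\delta.
\]
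The function $u_r$ is defined on an interval, possibly empty. It is non-decreasing because $\xi$ is $1$--Lipschitz. We choose $\delta$ so that no $u_r$ takes the value $\delta$ at an end point of its domain or on an interval of positive length. This excludes only countably many values. Then $F$ meets each mirror at most once.

We claim that $F(\partial\tilde Y)$ misses $H_r$. Otherwise $R\alpha$ would be a boundary line of $\tilde Y$ along which $\xi$ decreases. Let $\gamma'$ be the golden element of that line, and put $\theta'=\gamma'-\gamma'^{-1}$. The map $R$ sends the expanding and contracting lines of $\gamma'$ in $V_2$ to the contracting and expanding lines in $V_1$. So the off-diagonal part of $r$ anticommutes with $\theta'$, while the diagonal part commutes with it. By Lemma \ref{wall} (1) the diagonal part has square $1/5$. This is impossible, since its entries are rational. Thus the boundary axes are free.

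Now consider an interior intersection point. In oriented Fermi coordinates $(t,y)$ along $R\alpha$, the difference between $z$ and $R\alpha(\xi(z)+\delta)$ is
\[
\big(t-\xi(t,y)-\delta,\ y\big).
\]
This map has local degree $+1$, since $u_r-\delta$ changes sign from negative to positive. A local equation of $H_r$ restricts to a holomorphic function on $\HH_1\times\HH_2$ which vanishes exactly on the graph of $R$. So the local intersection number of $F$ with $H_r$ is positive.

Finally, there are no intersections near the punctures. There $F$ has the form $J_1\oplus J_2$ with $J_2$ fixed. Let $k$ be the index of $\Lambda_1\oplus(\Lambda\cap V_2)$ in $\Lambda$. If $J_1\oplus J_2\in H_r$, then $r$ is an isometry of the associated inner product. Hence $kR$ maps a fixed basis of $\Lambda\cap V_2$ to two independent vectors of $\Lambda_1$ of bounded $J_1$--length. This cannot happen deep in a cusp. By local finiteness of the mirrors, there are finitely many intersection points in $Y$.

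{\it Step 4: the type.} Lemma \ref{recipe} and Proposition \ref{axis} give a Lefschetz fibration of some type $(2,s)$ over an annulus, with both boundary monodromies conjugate to $\ell$. Multiplying them by $\iota$, we obtain a block. Gluing its two ends gives a fibration of the same type over the torus. Theorem \ref{matsumoto} shows that $s\equiv4$ modulo $5$, and Proposition \ref{necessary} shows that $s\leq4$. Hence $s=4$.
\end{proof}

\subsection{The pair of pants}

The last block is a piece of a covering of a Shimura curve.

\begin{prop}\label{pants}
There is a block of type $(0,5)=[1,0]$ over a pair of pants.
\end{prop}

\begin{proof}
Define an endomorphism $\eta$ of $\Lambda=\OO^2$ by
\[
\eta(x)=M\bar x,\qquad M=\begin{pmatrix}2\sqrt5+3&1\\1&2\sqrt5-3\end{pmatrix}.
\]
Then $\eta\theta=-\theta\eta$ and $\eta^2=M\bar M=-10$. The form
\[
\omega(\eta x,y)=\Tr\big({}^t\bar x\,M\,\bar y/\sqrt5\big)
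\]
is symmetric. It is positive definite, because $M/\sqrt5$ is positive definite under both real embeddings. So $\theta$ and $\eta$ generate a quaternion algebra $\mathcal{B}$ over $\Q$ on which the adjoint for $\omega$ is the standard involution, and $-\eta/\sqrt{10}$ belongs to $\Sieg$.

The elements of norm one in $\mathcal{B}\otimes\R$ form a copy of $\SL(2,\R)$ in $\Sp(V)$. The orbit of $-\eta/\sqrt{10}$ under this group is $\HH=\Sieg\cap(\mathcal{B}\otimes\R)$, a totally geodesic complex curve.

The curve $\HH$ lies in no mirror. Otherwise $\mathcal{B}$ would preserve a rational eigenspace of a splitting. That eigenspace would be a line over $\Q(\sqrt5)$ on which $\eta$ is antilinear, so $-10$ would be a norm. This is false, since $2$ is inert in $\OO$. As the mirrors are totally geodesic, $\HH$ meets them transversely and positively.

Put
\[
\theta'=-3\theta+2\eta,\qquad \gamma'=\frac{3+\theta'}2=3-3\phi+\eta.
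\]
We have $\theta'^2=5$ and $\theta\theta'+\theta'\theta=-30$. So $\gamma'$ is an integral element of norm one, and $\gamma$, $\gamma'$, $\gamma\gamma'$ have traces $3$, $3$, $-3$ in $\SL(2,\R)$. By Fricke's criterion (see \cite{Go}), $\gamma$ and $\gamma'$ generate a Fuchsian group whose convex core is a pair of pants $Y$ with these three boundary elements.

The boundary lines of $\tilde Y\subset\HH$ are axes of conjugates of the golden elements $\gamma$, $\gamma'$ and $-\gamma\gamma'$. We move them to free axes by a $C^1$--small equivariant perturbation of the inclusion $\tilde Y\to\Sieg$. The intersections with mirrors remain transverse and positive. Lemma \ref{recipe} and Proposition \ref{axis} give a Lefschetz fibration $f$ of some type $(0,s)$ over $Y$, with boundary monodromies $\ell$, $\ell$, $\kappa$. Multiplying the first two by $\iota$ gives a block.

To find $s$, we apply Theorem \ref{meyer} with $A_1=\gamma$ and $A_2=\gamma'$. The separating fibers act trivially on $V$ and do not affect the form. In terms of $v=(1-\gamma')y=(\gamma^{-1}-1)x$ we have $x+y=-(\theta+\theta')v/2$. So $\tau(f)$ is up to sign the signature of $\omega((\theta+\theta')v,v')$ on $V$. Since $(\theta+\theta')^2=-20$, the element $\theta+\theta'$ is a real multiple of a point of $\HH$, and this form is definite. Thus $\tau(f)=\pm4$.

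Gluing two copies of $f$ gives a fibration of type $(0,2s)$ over a closed surface. By \eqref{tau} we have $8s/5=\pm8$, and so $s=5$.
\end{proof}

\section{Realization of types}

In this section we assemble the blocks and prove the main theorem.

\begin{thm}\label{main}
Let $h,n,s$ be non-negative integers with $(n,s)\neq(0,0)$. A genus two Lefschetz fibration of type $(n,s)$ over a closed oriented surface of genus $h$ exists if and only if $n+2s$ is divisible by $10$ and one of the following conditions holds:

{\rm (i)} $h\geq1$ and $s\leq2n+10(h-1)$;

{\rm (ii)} $h=0$, $s\leq2n-10$, and $n+2s\geq20$;

{\rm (iii)} $h=0$ and $(n,s)$ is one of $(4,3)$, $(6,2)$, $(6,7)$, $(12,19)$.

\noindent
The total space can be chosen simply connected exactly in case {\rm (ii)}.
\end{thm}

\begin{proof}
The conditions are necessary by Theorem \ref{matsumoto} and Proposition \ref{necessary}. In cases (i) and (iii) the first Betti number is positive. The types in (iii) are known to occur: $(6,2)=[1,3]$ is due to Matsumoto \cite{Ma}, and $(4,3)=[1,2]$, $(6,7)$ and $(12,19)$ are the types of Xiao's fibrations of degrees $3$, $4$ and $5$ \cite{Xi} (see also \cite{BK,Sz}).

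{\it Case} (ii). We have $\lambda\geq2$ and $\lambda+2\leq m\leq5\lambda$. A simply connected fibration of type $[2,5]=(10,5)$ was found by Baykur and Korkmaz \cite{BK}. We realize every other type by a full fibration.

For $m=\lambda+2$, join two disks of type $[1,2]$ by a chain of $\lambda-2$ annuli. The group $G$ is abelian by Proposition \ref{disk}, and the vanishing cycles of each disk span a sublattice of index $5$ in $\Lambda$. The element $\Delta_1$ commutes with $K$. It does not preserve the sublattice \eqref{span}, since it sends $[a]+2[b]$ to $-[a]+2[b]$. Regluing the first disk by $\Delta_1$ if necessary, we may therefore assume that the two sublattices are different. They then generate $\Lambda$, and the fibration is full.

Gluing two disks, one of which has type $[1,4]$ or $[1,5]$, gives full fibrations of types $[2,m]$ for $6\leq m\leq10$. The relation $(\zeta_1\cdots\zeta_5)^6=1$ gives a full fibration of type $[3,15]$. We can collect $\zeta_1^2\zeta_3^2$ from its first ten factors by Hurwitz moves and apply \eqref{lantern}. This gives a full fibration of type $[3,14]$.

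The remaining types follow by induction on $\lambda$, since a fiber sum with a full fibration is full. If $\lambda\geq3$ and $\lambda+3\leq m\leq5\lambda-2$, choose $m'\in\{m-2,m-3\}$ with
\[
\lambda+1\leq m'\leq5\lambda-5,\qquad [\lambda-1,m']\neq[2,5],
\]
and take a fiber sum of types $[\lambda-1,m']$ and $[1,m-m']$. If $\lambda\geq4$ and $m\geq5\lambda-1$, take a fiber sum of types $[\lambda-2,m-10]$ and $[2,10]$.

{\it Case} (i). Put $j=\lambda-m$. We have $\lambda\geq1$, $0\leq m\leq5\lambda$ and $j\leq2h-2$. A fiber sum with a trivial bundle raises the genus of the base, so it suffices to realize $[\lambda,m]$ over a surface of genus at most $h$.

If $j\leq-2$, the type occurs over the sphere unless it is $[1,4]$ or $[1,5]$. These two occur over the torus, as unions of a disk and the block of Lemma \ref{torus}.

If $j=-1$, we join a disk of type $[1,2]$ to the one-holed torus by a chain of $\lambda-1$ annuli. If $j=0$, we glue $\lambda$ annuli in a cycle. In both cases the base is a torus.

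If $j\geq1$, we glue $j$ pairs of pants, together with one one-holed torus when $j$ is odd, into a closed connected surface. Its genus is $\lceil j/2\rceil+1\leq h$. Inserting $m$ annuli along one of the gluing circles gives a fibration of type $[j+m,m]=[\lambda,m]$. This completes the proof.
\end{proof}

\section{Applications and remarks}

In this section we draw four consequences of Theorem \ref{main} and add two remarks.

Two fibrations over the same base are {\it stably isomorphic} if they become isomorphic after fiber sums with equally many copies of the fibration given by $(\zeta_1\cdots\zeta_5\zeta_5\cdots\zeta_1)^2=1$. In genus two this happens if and only if they have the same type \cite{EK}.

\begin{cor}
The stable isomorphism classes of genus two Lefschetz fibrations over a closed surface of genus $h$ correspond bijectively to $(0,0)$ and the pairs listed in Theorem \ref{main}.
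\end{cor}

For a closed $4$--manifold with Euler characteristic $\chi$, put $\chi_h=(\chi+\Sign)/4$ and $c_1^2=2\chi+3\Sign$ as usual.

\begin{cor}\label{chern}
A pair of integers $(\chi_h,c_1^2)$ is realized by a simply connected closed $4$--manifold with a genus two Lefschetz fibration if and only if $\chi_h\geq1$ and $2\chi_h-6\leq c_1^2\leq6\chi_h-4$.
\end{cor}

\begin{proof}
The base must be a sphere, and then $\chi_h=\lambda-1$ and $c_1^2=7\lambda-m-8$. The stated inequalities are equivalent to $\lambda\geq2$ and $\lambda+2\leq m\leq5\lambda$.
\end{proof}

A fibration over the sphere is {\it indecomposable} if it is not a fiber sum of two fibrations which both have singular fibers.

\begin{cor}\label{indec}
For every integer $\lambda\geq11$ there is an indecomposable genus two Lefschetz fibration over the sphere with $6\lambda+2$ singular fibers and simply connected total space. In particular, no finite set of genus two fibrations over the sphere generates all of them under fiber sums.
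\end{cor}

\begin{proof}
Take a simply connected fibration of type $[\lambda,\lambda+2]$. The number $m-\lambda$ is additive under fiber sums, and is positive for every fibration over the sphere with a singular fiber. In a decomposition both summands would therefore have $m-\lambda=1$. By Proposition \ref{necessary} each would have $\lambda\leq5$, which is impossible.
\end{proof}

Let $N(2,h)$ be the least positive number of singular fibers of a genus two Lefschetz fibration over a closed surface of genus $h$ (see Korkmaz and Ozbagci \cite{KO}). It is known that $N(2,0)=7$ \cite{Oz,Xi}. Monden \cite{Mo} showed that $N(2,1)$ is $6$ or $7$, that $N(2,2)$ is $5$ or $6$, and that $N(2,h)=5$ for $h\geq3$.

\begin{cor}\label{minimal}
We have $N(2,1)=6$, and $N(2,h)=5$ for all $h\geq2$.
\end{cor}

\begin{proof}
The number of singular fibers is $5\lambda+m$. By Theorem \ref{main} the minimum is attained by $[1,1]$ for $h=1$, and by $[1,0]$ for $h\geq2$.
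\end{proof}

\begin{rem}\label{conflict}
The equality $N(2,1)=7$ is stated in \cite{SY}. It is incompatible with the fibration of type $(2,4)$ over the torus obtained from Proposition \ref{annulus}, and we have not located the source of the discrepancy. Xiao's holomorphic fibration of degree six has type $(12,24)$ over an elliptic curve \cite{Xi}. So the type $(2,4)$ cannot be excluded by a homogeneous inequality in $n$ and $s$.
\end{rem}

\begin{rem}
Our construction uses the fact that every principally polarized abelian surface is the Jacobian of a stable curve. We do not obtain the geography of hyperelliptic Lefschetz fibrations of higher genus. Nor do we decide the question raised in \cite{EK} of whether one stabilization always suffices. The fibrations of type $[\lambda,\lambda+2]$ give a supply of test cases for that question, since each circle between two blocks can be reglued by any element of the centralizer of $\kappa$.
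\end{rem}

\end{document}
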